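\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\title{Uniform dimension estimates and absolute continuity\\ for overlapping self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider self-affine measures whose maps share a diagonal linear part with distinct positive entries. We compute their $L^q$ spectrum with respect to the natural rectangles, for $1<q\le\infty$, with no separation hypothesis. For the self-affine Bernoulli convolutions studied by Shmerkin \cite{Sh06}, this determines exactly when the expected dimension bound holds uniformly at every point. Throughout the supercritical region we obtain a density in $L^q$ for all finite $q$, provided the two contraction ratios avoid a set of Hausdorff dimension zero.
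\end{abstract}

\section{Introduction}

For $0<\gamma<\lambda<1$, let $\mu_{\gamma,\lambda}$ be the law of $\sum_{k\ge0}\om_k(\gamma^k,\lambda^k)$, where the $\om_k$ are independent and uniform in $\{0,1\}$. Its support $K_{\gamma,\lambda}$ is a self-affine set. This is the simplest family in which non-conformality and overlaps occur together. Przytycki and Urba\'nski \cite{PU} treated the case without overlaps. Shmerkin \cite{Sh06} proved that
\begin{equation}\label{eq:D}
\dim_H K_{\gamma,\lambda}=\dim_B K_{\gamma,\lambda}=D(\gamma,\lambda):=1+\frac{\log(2\lambda)}{\log(1/\gamma)}
\end{equation}
for almost every pair with $\gamma\lambda<1/2<\lambda$. He also obtained an $L^2$ density for almost every pair in part of the region $\gamma\lambda>1/2$.

The first result has since been made explicit. Let $\cR$ be the set of roots of non-zero polynomials with coefficients in $\{-1,0,1\}$. Building on \cite{Ho,Va,Ra23}, Rapaport and Ren \cite{RR} showed that $\mu_{\gamma,\lambda}$ has the expected dimension whenever $\gamma,\lambda\notin\cR$. After the exact overlaps conjecture on the line was proved by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK}, Rapaport \cite{Ra26} extended this to arbitrary digits, assuming that no coordinate has exact overlaps.

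These theorems control the mass of small balls around \emph{typical} points. They do not bound the mass around the worst points, and they do not give the correlation dimension, which is what one needs for $L^2$ densities. Results of this stronger kind are known for self-similar measures under exponential separation \cite{Sh19,CS} and, in terms of the projections, for carpets whose pieces do not overlap \cite{FW}. We ask for which parameters \eqref{eq:D} holds in the uniform sense.

The answer involves only exact coincidences. Let $N_n(x)$ be the largest number of words $u\in\{0,1\}^n$ that give the same value of $\sum_{k<n}u_kx^k$. This sequence is supermultiplicative, so $N(x)=\lim N_n(x)^{1/n}$ exists, and $N(x)=1$ exactly when $x\notin\cR$.

\begin{theorem}\label{th:main}
Let $0<\gamma<\lambda<1$ and $\gamma\lambda<1/2<\lambda$. The following are equivalent.
\begin{enumerate}
\item For every $\eps>0$ there is $C$ such that
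\[
\mu_{\gamma,\lambda}(B(x,r))\le C\,r^{D(\gamma,\lambda)-\eps}\qquad\text{for all }x\in\R^2,\ 0<r<1.
\]
\item No non-zero polynomial with coefficients in $\{-1,0,1\}$ vanishes at both $\gamma$ and $\lambda$, and moreover $N(\lambda)\le2\lambda$ and $N(\gamma)\le1/\lambda$.
\end{enumerate}
In particular, the first statement holds whenever $\gamma,\lambda\notin\cR$.
\end{theorem}

Since $D(\gamma,\lambda)$ is always an upper bound for the box dimension, the first statement implies \eqref{eq:D}. The $\eps$ cannot be removed in general, because the Hausdorff measure in the critical dimension may vanish \cite[Section 4.3]{Sh06}.

When $\gamma\lambda\ge1/2$ and $\gamma,\lambda\notin\cR$, we obtain the same estimate with exponent $2-\eps$. This leads to our second result.

\begin{theorem}\label{th:mainbis}
There is a set $E\subset(0,1)$ of Hausdorff dimension zero such that the following holds for all $\gamma<\lambda$ in $(0,1)\setminus E$.
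\begin{enumerate}
\item If $\gamma\lambda>1/2$, then $\mu_{\gamma,\lambda}$ has a density which lies in $L^q$ for every finite $q$. In particular, $K_{\gamma,\lambda}$ has positive area.
\item If $\gamma\lambda>1/\sqrt2$, then the density is continuous.
\end{enumerate}
\end{theorem}

Thus the exceptional pairs form a set of dimension at most $1$, and this bound is sharp (Section \ref{sec:exc}). Mere absolute continuity for almost every pair can be obtained by combining \cite{RR}, Solomyak's Fourier decay theorem \cite{So} and the argument of \cite{Sh14}. The new features are the integrability of the density and the size of the exceptional set. Both theorems are special cases of results for arbitrary digits and weights in $\R^d$; see Theorems \ref{th:Lq} and \ref{th:ac} and Corollary \ref{cor:balls}.

We first prove an entropy formula for the projections of \emph{all} ergodic measures, and then pass to $L^q$ norms by a variational principle. This reverses the route of Jordan and Rapaport \cite{JR}, who deduced such a formula on the line from \cite{Sh19}. From \cite{OA,KK} we take the idea of comparing a block of digits with a sum of independent copies of itself. From \cite{Ra23,RR} we take the non-conformal partitions and the induction on the coordinates. Those papers rely on the independence of the digits, which we do not have. To replace it, we delete a small random proportion of long blocks, which makes a block nearly independent of everything that remains.

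Section \ref{sec:dim} deals with dimensions and Section \ref{sec:ac} with densities. Section \ref{sec:ext} contains further consequences and the questions that we have not been able to settle.

\section{$L^q$ dimensions}\label{sec:dim}

Let $M=\mathrm{diag}(\lambda_1,\dots,\lambda_d)$, where $1>\lambda_1>\dots>\lambda_d>0$. Let $\Lambda$ be a finite alphabet and let $b_a\in\R^d$, $a\in\Lambda$, be arbitrary digits. For $\om\in\Lambda^\Z$ and a set $I\subset\Z$ which is bounded below, put
\[
X_I=\sum_{k\in I}M^kb_{\om_k},\qquad X_n=X_{[0,n)},\qquad X_\infty=X_{[0,\infty)}.
\]
We write $\om_I$ for the restriction of $\om$ to $I$, and $\sigma$ for the shift. For $J\subset[d]=\{1,\dots,d\}$, let $\pi_J$ be the coordinate projection and $\chi(J)=\sum_{i\in J}\chi_i$, where $\chi_i=\log(1/\lambda_i)$. Shannon entropy and mutual information are denoted by $H$ and $\II$. In this section, constants $C$ and $O(1)$ depend only on $M$, $\Lambda$ and the digits.

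For $s\in\Z$, let $|x|_s=|M^{-s}x|$, where $|\cdot|$ is the maximum norm. Let $\cD_s$ be the partition of $\R^d$ into products of dyadic intervals whose $i$-th side has length in $(\lambda_i^s/2,\lambda_i^s]$. These partitions are nested. We write $[x]_s$ for the cell containing $x$, and $[x]_s^J$ for its image under $\pi_J$.

A variable which is known up to $O(1)$ possibilities has conditional entropy $O(1)$. Hence an entropy involving $[X]_s$ changes by $O(1)$ if we move $X$ by $O(1)$ in the norm $|\cdot|_s$, translate it by a vector determined by the conditioning, or use another grid with comparable sides. We use this throughout.

For instance, if $[k,l)\subset[0,n)$, then $[X_n]^J_n$ and $\om_{[0,k)}$ determine $[M^{-k}X_{[k,l)}]^J_{l-k}$ up to $O(1)$ possibilities. So for any random word, and any partition of $[0,n)$ into intervals $[k,l)$, the chain rule gives
\begin{equation}\label{eq:sub}
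H\big(\om_{[0,n)}\mid[X_n]_n^J\big)\le\sum_{[k,l)}\Big(H\big(\om_{[k,l)}\mid[M^{-k}X_{[k,l)}]^J_{l-k}\big)+C\Big).
\end{equation}

Suppose now that $\om$ has a shift-invariant law $\rho$, with entropy $h$. Define
\[
A_n^J=H\big(\om_{[0,n)}\mid[X_n]^J_n\big),\qquad \alpha(J)=\lim_n\frac{A_n^J}n=\inf_n\frac{A_n^J+2C}n,
\]
\[
\kappa(J)=h-\alpha(J)=\lim_n\frac{H([X_n]_n^J)}n,\qquad g(J)=\lim_n\frac{H(\pi_JX_n)}n.
\]
The limits exist by subadditivity, and $\alpha(\varnothing)=h$. The number $g(J)$ is a Garsia entropy: it depends only on exact coincidences. We abbreviate $\alpha=\alpha([d])$ and $\kappa=\kappa([d])$. Most of the work goes into the following statement.

\begin{proposition}\label{prop:main}
If $\rho$ is ergodic, then for every $J\subset[d]$,
\[
\kappa(J)=\min_{J'\subset J}\big\{g(J')+\chi(J\setminus J')\big\}.
\]
\end{proposition}

We need three lemmas. The first says that conditioning on an event does not lower the entropy rate. For an event $\cE$, let $H_\cE$ be $\PP(\cE)$ times the entropy computed under $\PP(\,\cdot\mid\cE)$. For conditional entropies we have
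\begin{equation}\label{eq:events}
H-\log2\le H_\cE+H_{\cE^c}\le H.
\end{equation}

\begin{lemma}\label{lem:events}
Let $\rho$ be ergodic. There are numbers $\delta_L\to0$ such that, on any probability space carrying $\om$ and a variable $U$ independent of $\om$,
\[
H_\cE\big([X_L]_L^J\mid\om_{<0},U\big)\ge\big(\PP(\cE)\kappa(J)-\delta_L\big)L
\]
for all events $\cE$, all $J$ and all $L\ge1$.
\end{lemma}

\textit{Proof}. Fix $n$ and let $f(\om)=-\log\PP(\om_{[0,n)}\mid[X_n]_n^J)$, so that $f\ge0$ and $\EE f=A_n^J$. Cut $[0,L)$ at the points of one residue class modulo $n$, and apply \eqref{eq:sub} under $\PP(\,\cdot\mid\cE)$. By Gibbs' inequality, the entropy corresponding to $[k,k+n)$ is at most $\EE(f\circ\sigma^k\mid\cE)$. Averaging over the residue classes,
\[
H_\cE\big(\om_{[0,L)}\mid[X_L]^J_L\big)\le\EE\Big(\mathbf 1_\cE\sum_{k=0}^{L-1}\frac{f\circ\sigma^k+C}n\Big)+O(n).
\]
Since $n$ is arbitrary, the $L^1$ ergodic theorem gives, uniformly in $\cE$,
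\begin{equation}\label{eq:upper}
H_\cE\big(\om_{[0,L)}\mid[X_L]^J_L\big)\le\PP(\cE)\alpha(J)L+o(L).
\end{equation}
Now $H(\om_{[0,L)}\mid\om_{<0},U)=hL$. By \eqref{eq:events}, and by \eqref{eq:upper} for $\cE^c$ and $J=\varnothing$,
\[
H_\cE(\om_{[0,L)}\mid\om_{<0},U)\ge\PP(\cE)hL-o(L).
\]
Subtracting \eqref{eq:upper} and using the chain rule proves the lemma. $\blacksquare$

\medskip

The second lemma concerns the entropy of a block which is hidden below its natural scale. Fix $m$ and let $F=X_m$, where $\om_{[0,m)}$ has any law. For $s\ge m$, let $\cG_s$ be the grid of translates of $M^s[0,1)^d$, shifted by a uniformly random vector. The shifts are independent of each other and of all other variables. Let $\cF_s$ be the $\sigma$-algebra generated by the grids $\cG_t$ and the cells $\cG_t(F)$, for $m\le t\le s$. Given $s$, let $F'$ be a conditionally independent copy of $F$ given $\cF_s$. Then $|F-F'|_s<1$. Put
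\[
u_{s,j}=\PP\big(|F-F'|_{s+j}\ge1\mid\cF_s\big).
\]
This increases with $j$, and it vanishes for all large $s$ because $F$ takes finitely many values.

\begin{lemma}\label{lem:thick}
For every $\beta>0$ there are $c>0$ and $j\ge1$, independent of $m$ and of the law of $F$, with the following property. If $H(F\mid\cF_m)\ge\beta m$, then $\EE u_{s,j}\ge c$ for at least $cm$ integers $s\ge m$.
\end{lemma}

The use of random partitions and of independent copies follows \cite{OA,KK}; see also \cite[Theorem 3.4]{Ra26}. Those papers bound a sum over all scales from below. We need to know that a fixed amount is present at many individual scales.

\medskip

\textit{Proof}. Let $\psi(u)=u\log(e/u)$ on $[0,1]$ and $\psi(u)=1$ for $u\ge1$. This function is concave, non-decreasing and subadditive, and $\psi(uv)\le\psi(u)\psi(v)$ for $u,v\le1$. If $A,A'$ are independent copies of a discrete variable, then
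\begin{equation}\label{eq:psi}
\psi(\PP(A\ne A'))\le CH(A),
\end{equation}
and the reverse inequality holds, up to a constant, when $A$ takes $O(1)$ values. To see this, let $1-u$ be the mass of the largest atom, so that $u\le\PP(A\ne A')\le2u$. We have $H(A)\ge u\log(1/u)$ if $u\le1/2$, and $H(A)\ge\log2$ otherwise. The reverse bound is Fano's inequality.

Put $\Sigma_j=\sum_{s\ge m}\EE\psi(u_{s,j})$. The grid $\cG_{s+1}$ separates two points $x,y$ with probability at most $C|x-y|_s$. So the reverse form of \eqref{eq:psi} and Jensen's inequality give
\[
\beta m\le\sum_{s\ge m}H\big(\cG_{s+1}(F)\mid\cF_s,\cG_{s+1}\big)\le C\sum_{s\ge m}\EE\,\psi\big(\EE(|F-F'|_s\mid\cF_s)\big).
\]
As $\EE(|F-F'|_s\mid\cF_s)\le\sum_{j\ge1}\lambda_1^{j-1}u_{s,j}$, we obtain
\begin{equation}\label{eq:lowerS}
\beta m\le C\sum_{j\ge1}j\lambda_1^j\,\Sigma_j.
\end{equation}

Next take $n$ independent copies $F^1,\dots,F^n$, each with its own grids, and let $u^i_{s,j}$ be the corresponding variables. We claim that
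\begin{equation}\label{eq:copies}
\sum_{s\ge m}\EE\,\psi\big(u^1_{s,j}+\dots+u^n_{s,j}\big)\le C\,(j+\log 2n)\,m\log 2n.
\end{equation}
The sum $G=F^1+\dots+F^n$ takes at most $(n+1)^{|\Lambda|m}$ values, so $H(G)\le Cm\log2n$. Let $l=\lceil\log(4dn)/\chi_1\rceil$, and let $V$ be an independent vector, uniform in a cell of $\cD_{m-l}$. Condition on $\cF_s^1,\dots,\cF_s^n$. Then $G$ lies in a known box with sides $n\lambda_i^s$. With probability at least $1/2$, the translate of this box by $V$ lies in a single cell of $\cD_{s-l}$.

If $G'$ is a conditionally independent copy of $G$, then $G-G'$ is distributed as a sum of independent symmetric vectors $\Delta_i=F^i-(F^i)'$. L\'evy's inequality \cite[Proposition 2.3]{LT} gives, for the conditional probabilities,
\[
2\,\PP(|G-G'|_{s+j}\ge1)\ge\PP\big(\max_i|\Delta_i|_{s+j}\ge1\big)\ge\tfrac12\min\Big\{1,\sum_iu^i_{s,j}\Big\}.
\]
By \eqref{eq:psi}, and because conditioning reduces entropy,
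\[
\EE\,\psi\Big(\sum_iu^i_{s,j}\Big)\le C\,H\big([G+V]_{s+j}\mid[G+V]_{s-l},V\big).
\]
The sum over $s$ of the entropies on the right is at most $(j+l)H(G)$. This proves \eqref{eq:copies}.

For $n=1$ we get $\Sigma_j\le Cjm$. Together with \eqref{eq:lowerS} and monotonicity in $j$, this yields $j$ and $c_1>0$, depending only on $\beta$, such that $\Sigma_j\ge c_1m$. Fix this $j$.

Call $s$ \emph{thin} if $\EE u_{s,j}\le1/(2n)$. For such $s$, write $u^i=u^i_{s,j}$ and $w=\sum_iu^i$. If $w\le2$, then
\[
\sum_i\psi(u^i)\le n\psi(w/n)\le2n\psi(1/n)\psi(w/2)\le2(1+\log n)\psi(w).
\]
The event $\{w-u^i\le1\}$ is independent of $u^i$, has probability at least $1/2$, and implies $w\le2$. Therefore $n\,\EE\psi(u_{s,j})\le4(1+\log n)\,\EE\psi(w)$. By \eqref{eq:copies}, the thin scales contribute at most
\[
C(j+\log2n)(\log2n)^2\,m/n
\]
to $\Sigma_j$. Choose $n=n(\beta)$ so that this is at most $c_1m/2$. Since $\psi\le1$, at least $c_1m/2$ scales are not thin. $\blacksquare$

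\medskip

For an ergodic process, the information which a long block shares with its future is $o(m)$. However, the past and the future together may determine the block. Random deletion removes this difficulty, much as in the area theorem of coding theory.

Fix $0<\eps<1$ and integers $m,n_0\ge1$. Mark each integer independently with probability $\eps/m$, and let
\[
S=\Z\setminus\bigcup_{k\text{ marked}}[k,k+m).
\]
Let $T$ be uniform in $\{0,\dots,n_0-1\}$, with $\om$, $T$ and the marks independent. Put
\[
U=(S,T),\qquad Y=X_{(S\cap[-T,\infty))\setminus[0,m)},\qquad Z=X_m+Y.
\]

\begin{lemma}\label{lem:erase}
If $m$ is large enough in terms of $\rho$ and $\eps$, then:
\begin{enumerate}
\item[(a)] $\II(\om_{[0,m)};Y\mid U)\le C\eps m$.
\item[(b)] $H(\om_{[0,m)}\mid Z,\om_{<0},U)\ge(\alpha-C\eps)m$.
\item[(c)] Given $t\ge L\ge1$, for all sufficiently large $n_0$,
\[
H\big([Z]_t\mid[Z]_{t-L},U\big)\le(\kappa+C\eps)L+C.
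\]
\end{enumerate}
\end{lemma}

\textit{Proof}. (a) Fix $R\ge m$. For each realization of the marks,
\[
nh\le H(\om_{S\cap[0,n)})+\sum_{k\in[0,n)\text{ marked}}H\big(\om_{[k,k+m)}\mid\om_{S\cap[k-R,k+R)}\big)+O(R).
\]
The set $S\setminus[k,k+m)$ is independent of whether $k$ is marked, and it equals $S$ when $k$ is marked. So the expectation of the sum is $n\eps f_R/m$, where
\[
f_R=H\big(\om_{[0,m)}\mid\om_{(S\cap[-R,R))\setminus[0,m)},S\big).
\]
There is $C_\eps$, depending on $\rho$ and $\eps$, such that $H(\om_I)\le(h+\eps^2)|I|+C_\eps$ for all intervals $I$. The number of intervals making up $S\cap[0,n)$ is at most one more than the number of marks in $[0,n)$, and $\PP(0\in S)\le1-\eps+\eps^2$. Taking expectations and letting $n\to\infty$,
\[
h\le(h+\eps^2)(1-\eps+\eps^2)+\eps\,(C_\eps+f_R)/m.
\]
Thus $f_R\ge(h-C\eps)m$ for large $m$, uniformly in $R$. Letting $R\to\infty$ gives $H(\om_{[0,m)}\mid Y,U)\ge(h-C\eps)m$. Since $H(\om_{[0,m)})\le(h+\eps)m$ for large $m$, (a) follows.

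(b) Put $Z_k=X_{S\cap[k,\infty)}$. The cell $[Z_0]_n$ is determined, up to $O(1)$ possibilities, by $S$, $[X_n]_n$ and the deleted letters in $[0,n)$. Hence
\begin{equation}\label{eq:Z0}
H([Z_0]_n\mid S)\le(\kappa+C\eps)n+o(n).
\end{equation}
As $H(\om_{[0,n)}\mid\om_{<0},S)=nh$, it follows that
\[
H\big(\om_{[0,n)}\mid[Z_0]_n,\om_{<0},S\big)\ge(\alpha-C\eps)n-o(n).
\]
Expand the left side by the chain rule into blocks $[k,k+m)$. If $k+R\le n$, then $[Z_0]_n$, $\om_{<k}$ and $S$ determine $[M^{-k}Z_k]_R$ up to $O(1)$ possibilities. By stationarity of $(\om,S)$, letting $n\to\infty$ gives
\[
H\big(\om_{[0,m)}\mid[Z_0]_R,\om_{<0},S\big)\ge(\alpha-C\eps)m-O(1).
\]
Letting $R\to\infty$, we may replace $[Z_0]_R$ by $Z_0$. Now $Z_{-T}$ is a function of $(Z_0,\om_{<0},U)$. Also $Z=Z_{-T}$ when $[0,m)\subset S$, an event which is determined by $U$ and has probability at least $1-2\eps$. This proves (b).

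(c) Replacing $Z$ by $Z_{-T}$ changes the entropy by $O(\eps L)$. By stationarity and telescoping,
\begin{align*}
H\big([Z_{-T}]_t\mid[Z_{-T}]_{t-L},U\big)&=\frac1{n_0}\sum_{k=0}^{n_0-1}H\big([Z_0]_{t+k}\mid[Z_0]_{t+k-L},S\big)+O(1)\\
&\le\frac L{n_0}H\big([Z_0]_{t+n_0}\mid S\big)+O(1).
\end{align*}
Now apply \eqref{eq:Z0}. $\blacksquare$

\medskip

\textit{Proof of Proposition \ref{prop:main}}. By projecting the system we may assume that $J=[d]$. Write $\hat\imath=[d]\setminus\{i\}$. It is clear that
\begin{equation}\label{eq:trivial}
\kappa\le g([d]),\qquad\kappa\le\kappa(\hat\imath)+\chi_i\quad(1\le i\le d).
\end{equation}
By induction on $d$, starting from $\kappa(\varnothing)=g(\varnothing)=0$, it is enough to show that one of these is an equality. Suppose instead that all of them hold with a margin $2\beta>0$.

Let $c,j$ be given by Lemma \ref{lem:thick}. We choose $L$, $\ell$, $1/\eps$, $m$ and $n_0$ in this order, each sufficiently large in terms of the previous ones. Let $F=X_m$, and let $\cF_s,U,Y,Z$ be as above.

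\smallskip
\emph{Step 1: choice of a scale.} We have $H(F\mid\cF_m)=(g([d])-\kappa)m+o(m)\ge\beta m$. So there are at least $cm$ scales $s\ge m$ with $\EE u_{s,j}\ge c$. They form a finite set which does not depend on $n_0$. We may therefore assume that Lemma \ref{lem:erase}(c) holds for all $t$ between $L$ and the largest of them.

By Lemma \ref{lem:erase}(a), $\II(\om_{[0,m)};Y\mid\cF_m,U)\le C\eps m$. The same bound holds with $Z$ in place of $Y$. Indeed, $H(\om_{[0,m)}\mid\cF_m,U)\le(\alpha+\eps)m$. On the other hand, $(Z,\om_{<0},U)$ determines $F$ up to $O(1)$ in the norm $|\cdot|_m$, so Lemma \ref{lem:erase}(b) gives
\[
H(\om_{[0,m)}\mid Z,\cF_m,U)\ge H(\om_{[0,m)}\mid Z,\om_{<0},U)-O(1)\ge(\alpha-C\eps)m.
\]
The $\sigma$-algebras $\cF_s$ increase, and they are determined by $\om_{[0,m)}$ and the independent grids. By the chain rule,
\[
\sum_{s\ge m}\Big(\II(\cF_{s+\ell};Y\mid\cF_s,U)+\II(\cF_{s+\ell};Z\mid\cF_s,U)\Big)\le C\ell\eps m.
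\]
Fix a scale $s$ with $\EE u_{s,j}\ge c$ for which the summand is at most $C\ell\eps/c$.

\smallskip
\emph{Step 2: almost invariance.} Let $W$ be an independent vector, uniform in $M^s[0,1)^d$. For $k\in\{s,s+\ell\}$, let $\nu_k^Y$ and $\nu^Z_k$ be the conditional laws of $Y+W$ and $Z+W$ given $(\cF_k,U)$. Write $\|\cdot\|$ for total variation and $\tau_x$ for translation by $x$. By Pinsker's inequality,
\[
\EE\|\nu^Y_{s+\ell}-\nu^Y_s\|+\EE\|\nu^Z_{s+\ell}-\nu^Z_s\|\le C\sqrt{\ell\eps/c}.
\]
Given $\cF_{s+\ell}$, the vector $F$ lies in a set of $|\cdot|_s$-diameter at most $\lambda_1^\ell$. Because $Z=F+Y$ and we have added $W$, this gives $\|\nu^Z_{s+\ell}-\tau_F\nu^Y_{s+\ell}\|\le C\lambda_1^\ell$. Writing $\nu=\nu_s^Z$, we conclude that
\[
\EE\|\nu-\tau_F\nu_s^Y\|\le\eta:=C\big(\sqrt{\ell\eps/c}+\lambda_1^\ell\big).
\]
The same holds with $F'$ in place of $F$, so $\EE\|\tau_{F-F'}\nu-\nu\|\le2\eta$. With probability at least $c$ we have $|F-F'|_{s+j}\ge1$. By Markov's inequality, there is an $(\cF_s,U)$-measurable event of probability at least $c/2$ on which some difference $v$ of two values of $F$ satisfies
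\begin{equation}\label{eq:inv}
\lambda_d^j\le|v|_s\le1,\qquad\|\tau_v\nu-\nu\|\le4\eta/c.
\end{equation}
By the order of our choices, $\eta$ is as small as we wish in terms of $L$, $c$ and $j$.

\smallskip
\emph{Step 3: full entropy along an axis.} Choose an integer $r_0=r_0(L)\ge1$ such that $(\lambda_i/\lambda_{i+1})^{r_0}>\lambda_d^{-2L}$ for all $i<d$. The ratio of the moduli of two given non-zero coordinates of $M^{r-s}v$ lies in $[\lambda_d^L,\lambda_d^{-L}]$ for at most one $r\in r_0\Z$. Hence there are $r\in\{0,r_0,\dots,d^2r_0\}$ and $i\in[d]$ such that $y=M^{r-s}v$ satisfies
\[
\lambda_d^{\,j+d^2r_0}\le|y_i|\le1,\qquad|y_{i'}|\le\lambda_d^L|y_i|\quad(i'\ne i).
\]
A single pair $(r,i)$ works on an $(\cF_s,U)$-measurable event $\cE$ with
\[
\PP(\cE)\ge c':=\frac c{2d(d^2+1)}.
\]
Note that $c'$ does not depend on $L$. Put $t=s-r$; since $m$ is large, $t\ge L$.

For a probability measure $\theta$, let $\Phi(\theta)$ be the conditional entropy of $[x]_t$ given $[x]_{t-L}$ and $[x]_t^{\hat\imath}$, when $x$ has law $\theta$. The functional $\Phi$ is concave. It is also uniformly continuous in total variation, with a modulus independent of $t$, since each cell of $\cD_{t-L}$ contains at most $e^{CL}$ cells of $\cD_t$.

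On $\cE$, let $\theta$ be the uniform measure on the points $nv$ with $0\le n<\lambda_i^{-L}/|y_i|$. Under any translate of $\theta$, the pair $([x]_{t-L},[x]_t^{\hat\imath})$ takes $O(1)$ values, while each cell of $\cD_t$ has mass at most $2\lambda_i^L$. By concavity, $\Phi(\nu*\theta)\ge\chi_iL-O(1)$. The number of points $nv$ is bounded in terms of $L$ and $j$, so \eqref{eq:inv} makes $\|\nu*\theta-\nu\|$ as small as we wish. Thus $\Phi(\nu)\ge\chi_iL-O(1)$ on $\cE$.

Integrate over $\cE$, drop the conditioning on $\cF_s$, and remove $W$, which satisfies $|W|_t\le1$. We get
\begin{equation}\label{eq:sat}
H_\cE\big([Z]_t\mid[Z]_{t-L},[Z]_t^{\hat\imath},U\big)\ge\PP(\cE)\chi_iL-O(1).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} The event $[t-L,t)\subset S$ has probability at least $1-2\eps$. On this event, $Z$ is the sum of $X_{[t-L,t)}$, a function of $(\om_{<t-L},U)$, and a vector which is $O(1)$ in the norm $|\cdot|_t$. Given an event $\cE'$, intersect it with this one, condition further on $\om_{<t-L}$, and apply Lemma \ref{lem:events} to $\sigma^{t-L}\om$. This gives, for every $J'\subset[d]$,
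\[
H_{\cE'}\big([Z]_t^{J'}\mid[Z]_{t-L},U\big)\ge\big(\PP(\cE')\kappa(J')-\delta_L-C\eps\big)L-O(1).
\]
Use this with $(\cE',J')=(\cE,\hat\imath)$ and with $(\cE^c,[d])$, and add \eqref{eq:sat}. By the chain rule and \eqref{eq:events},
\[
\frac1LH\big([Z]_t\mid[Z]_{t-L},U\big)\ge\kappa+\PP(\cE)\big(\kappa(\hat\imath)+\chi_i-\kappa\big)-2\delta_L-C\eps-\frac CL.
\]
Comparing with Lemma \ref{lem:erase}(c), we find that $2\beta c'\le2\delta_L+C\eps+C/L$. This is false when $L$ is large and $\eps$ is small. $\blacksquare$

\medskip

We turn to self-affine measures. From now on $p=(p_a)_{a\in\Lambda}$ is a positive probability vector, the letters $\om_k$ are independent with law $p$ unless stated otherwise, and $\mu$ is the law of $X_\infty$. The R\'enyi entropies of a discrete variable, or of its law, are
\[
H_q(A)=\frac1{1-q}\log\sum_x\PP(A=x)^q,\qquad H_\infty(A)=-\log\max_x\PP(A=x).
\]
They are additive for independent pairs and do not increase under maps. Also,
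\begin{equation}\label{eq:renyi}
H_q(A,B)\le H_q(A)+\log n\quad\text{if, given $A$, there are at most $n$ values of $B$.}
\end{equation}
By subadditivity the limit $g_q(J)=\lim_n\frac1nH_q(\pi_JX_n)$ exists. The main result of this section is the following.

\begin{theorem}\label{th:Lq}
For all digits and weights, all $1<q\le\infty$ and all $J\subset[d]$,
\begin{equation}\label{eq:Lq}
\kappa_q(J):=\lim_{n\to\infty}\frac1nH_q\big([X_\infty]^J_n\big)=\min_{J'\subset J}\big\{g_q(J')+\chi(J\setminus J')\big\}.
\end{equation}
\end{theorem}

In words, mass concentrates on the natural rectangles only through exact coincidences in some coordinates, combined with the pigeonhole principle in the others.

\medskip

\textit{Proof}. We may take $J=[d]$. By \eqref{eq:renyi} we may replace $X_\infty$ by $X_n$, and the upper limit is at most the right side of \eqref{eq:Lq}.

For the lower bound, let $q'=q/(q-1)$, with $q'=1$ if $q=\infty$, and let $\varphi(\om)=-\log p_{\om_0}$. For any function $f$ on $\Lambda^n$,
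\begin{equation}\label{eq:var}
H_q(f)=\min_Q\Big\{H^Q(f)+q'\Big(\sum_{k<n}\int\varphi\circ\sigma^k\,dQ-H^Q(\om_{[0,n)})\Big)\Big\},
\end{equation}
where $Q$ runs over all laws on $\Lambda^n$ and $H^Q$ is Shannon entropy under $Q$. Indeed, the inner bracket is the relative entropy of $Q$ with respect to $p^n$. Its minimum, for a given law of $f$, is the relative entropy of the two laws of $f$. So \eqref{eq:var} reduces to the Gibbs variational principle
\[
\log\sum_xa_x^q=\max_w\sum_xw_x(q\log a_x-\log w_x),
\]
where $w$ runs over probability vectors. For $q=\infty$ it reduces to the identity $\log\max_xa_x=\max_w\sum_xw_x\log a_x$.

Let $Q_n$ be a minimizer for $f=[X_n]_n$. Then
\[
H_q([X_n]_n)=q'\sum_{k<n}\int\varphi\circ\sigma^k\,dQ_n-(q'-1)H^{Q_n}(\om_{[0,n)})-H^{Q_n}\big(\om_{[0,n)}\mid[X_n]_n\big).
\]
Extend $Q_n$ arbitrarily to $\Lambda^\Z$ and put $\rho_n=\frac1n\sum_{k<n}\sigma^kQ_n$. Pass to a subsequence which realizes the lower limit in \eqref{eq:Lq} and along which $\rho_n$ converges to an invariant measure $\rho$. Apply \eqref{eq:sub} to intervals of length $l$ and average over their position. Since conditional entropy is concave in the measure,
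\[
\frac1nH^{Q_n}\big(\om_{[0,n)}\mid[X_n]_n^{J'}\big)\le\frac{A_l^{J'}(\rho_n)+C}l+O(l/n)
\]
for $J'=\varnothing$ and for $J'=[d]$. Each $A_l^{J'}$ is a continuous function of the measure. Letting $n\to\infty$ and then $l\to\infty$, we get
\[
\liminf_n\frac1nH_q([X_n]_n)\ge\Psi(\rho):=q'\int\varphi\,d\rho-(q'-1)h_\rho-\alpha_\rho,
\]
where subscripts indicate the dependence on $\rho$.

On the compact convex set of invariant measures, $h_\rho$ and $\alpha_\rho$ are infima of continuous functions, and they are convex by \eqref{eq:events}. By Bauer's maximum principle, $\Psi$ attains its minimum at an extreme point. So we may assume that $\rho$ is ergodic. By Proposition \ref{prop:main}, there is $J'$ such that
\[
\Psi(\rho)=\kappa_\rho+q'\Big(\int\varphi\,d\rho-h_\rho\Big)=\chi([d]\setminus J')+g_\rho(J')+q'\Big(\int\varphi\,d\rho-h_\rho\Big).
\]
Finally, apply \eqref{eq:var} to $f=\pi_{J'}X_n$, taking for $Q$ the marginal of $\rho$. This shows that the last two terms add up to at least $g_q(J')$. $\blacksquare$

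\medskip

Next we pass from rectangles to cubes. For a box $R$ with sides parallel to the axes, let $H_q(\mu;R)$ be the R\'enyi entropy of $\mu$ on the grid of translates of $R$. The $L^q$ dimension of $\mu$ is
\[
D_q(\mu)=\lim_{r\to0}\frac{H_q(\mu;[0,r)^d)}{\log(1/r)}.
\]
In particular, $D_\infty(\mu)$ is the supremum of the exponents $s$ for which $\mu(B(x,r))=O(r^s)$ uniformly in $x$. We call the system \emph{free on the axes} if, for every $n$, each single coordinate of $X_n$ determines $\om_{[0,n)}$.

\begin{corollary}\label{cor:balls}
Let $1<q\le\infty$. Suppose that there are sets $J_1\subset\dots\subset J_d$ such that $J_k$ attains the minimum in \eqref{eq:Lq} for $J=[k]$. Then
\begin{equation}\label{eq:balls}
D_q(\mu)=\sum_{k=1}^d\frac{\kappa_q([k])-\kappa_q([k-1])}{\chi_k}.
\end{equation}
In particular, suppose that the system is free on the axes. Then $D_q(\mu)=d$ if $H_q(p)\ge\chi([d])$, and otherwise
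\[
D_q(\mu)=k+\frac{H_q(p)-\chi([k])}{\chi_{k+1}},\qquad\text{where }\chi([k])\le H_q(p)<\chi([k+1]).
\]
\end{corollary}

\textit{Proof}. Put $n_k=\lfloor\log(1/r)/\chi_k\rfloor$, $n_{d+1}=0$ and $I_k=[n_{k+1},n_k)$. By summation by parts, \eqref{eq:balls} is equivalent to
\begin{equation}\label{eq:goal}
H_q(\mu;[0,r)^d)=\sum_k|I_k|\,\kappa_q([k])+o(n_1).
\end{equation}

For a box $R$ with sides at most $1$, we have
\begin{equation}\label{eq:super}
H_q(\mu;M^nR)\ge H_q([X_n]_n)+H_q(\mu;R)-O(1).
\end{equation}
To see this, write $\mu=\sum_{B\in\cD_n}\PP(X_n\in B)\,\mu_B$, where each $\mu_B$ is an average of translates of $M^n\mu$. By Minkowski's inequality, the $\ell^q$ norm of $\mu_B$ on the grid of $M^nR$ is at most $C$ times that of $\mu$ on the grid of $R$. Each cell of the former grid is charged by $O(1)$ of the measures $\mu_B$, and \eqref{eq:super} follows.

Let $R_k\subset\R^k$ be the box with sides $\lambda_i^{n_i-n_{k+1}}$, $i\le k$. The sides of $R_d$ are comparable to $r$, and $R_k=M^{|I_k|}(R_{k-1}\times[0,1))$. Applied to the first $k$ coordinates, \eqref{eq:super} gives
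\[
H_q(\pi_{[k]}\mu;R_k)\ge|I_k|\,\kappa_q([k])+H_q(\pi_{[k-1]}\mu;R_{k-1})-o(n_1).
\]
Summing over $k$ proves the lower bound in \eqref{eq:goal}.

For the upper bound, let $A=(\pi_{J_k}X_{I_k})_{k\le d}$. By independence, $H_q(A)=\sum_k|I_k|g_q(J_k)+o(n_1)$. Let $k(i)$ be the least $k$ with $i\in J_k$, or $d+1$ if there is none. Since the sets $J_k$ increase, $A$ determines the $i$-th coordinate of $X_{n_{k(i)}}$. So, given $A$, the number of $r$-cubes which can contain $X_\infty$ is at most
\[
C\exp\sum_i\chi_i(n_i-n_{k(i)})=C\exp\sum_k|I_k|\,\chi([k]\setminus J_k).
\]
Now \eqref{eq:renyi} completes the proof of \eqref{eq:goal}.

If the system is free on the axes, then $g_q(J)=H_q(p)$ for $J\ne\varnothing$. Hence $\kappa_q([k])=\min\{H_q(p),\chi([k])\}$. We can take $J_k=\varnothing$ when $\chi([k])\le H_q(p)$, and $J_k=[k]$ otherwise. $\blacksquare$

\medskip

\textit{Proof of Theorem \ref{th:main}}. Interchange the coordinates, so that $\lambda_1=\lambda$ and $\lambda_2=\gamma$, and take $q=\infty$. Define $N(\gamma,\lambda)$ like $N(x)$, counting coincidences in both coordinates at once. By supermultiplicativity, it equals $1$ exactly when no non-zero polynomial with coefficients in $\{-1,0,1\}$ vanishes at both numbers. Theorem \ref{th:Lq} gives
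\begin{align*}
\kappa_\infty([1])&=\log\min\Big\{\frac2{N(\lambda)},\frac1\lambda\Big\},\\
\kappa_\infty([2])&=\log\min\Big\{\frac2{N(\gamma,\lambda)},\frac2{\gamma N(\lambda)},\frac2{\lambda N(\gamma)},\frac1{\gamma\lambda}\Big\}.
\end{align*}
Since $2\lambda<1/\gamma$, the second statement of the theorem is equivalent to
\begin{equation}\label{eq:two}
\kappa_\infty([1])=\chi_1\quad\text{and}\quad\kappa_\infty([2])\ge\log2.
\end{equation}
If $\kappa_\infty([1])=\chi_1$, then Corollary \ref{cor:balls} applies with $J_1=\varnothing$, and
\[
D_\infty(\mu)=D(\gamma,\lambda)+\frac{\kappa_\infty([2])-\log2}{\chi_2}.
\]
So \eqref{eq:two} implies the first statement. For the converse it remains to deduce $\kappa_\infty([1])=\chi_1$ from the first statement.

Let $I$ be an interval of length $(\gamma/\lambda)^n$. The map $M^n$ sends the part of the support lying in $I\times\R$ to a set of diameter $O(\gamma^n)$, and $\mu\ge2^{-n}M^n\mu$. As $\gamma^{D(\gamma,\lambda)}=\gamma/(2\lambda)$, the first statement gives $\mu(I\times\R)\le C_\eps|I|\gamma^{-\eps n}$ for every $\eps>0$. This yields $\kappa_\infty([1])=\chi_1$. $\blacksquare$

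\section{Positive Lebesgue measure}\label{sec:ac}

To obtain densities we combine Corollary \ref{cor:balls} with Fourier decay, following Shmerkin \cite{Sh14} and Shmerkin and Solomyak \cite{ShS}. The decay comes from the argument of Erd\H{o}s and Kahane (see \cite{PSS}), which Solomyak \cite{So} adapted to the self-affine setting. We need a form in which the exceptional set is described one coordinate at a time, so we include a proof. In this section $\|x\|$ is the distance from $x$ to $\Z$.

\begin{lemma}\label{lem:EK}
There is a set $E_0\subset(0,1)$ of Hausdorff dimension zero with the following property. If $\lambda_1,\dots,\lambda_d\in(0,1)\setminus E_0$ are distinct, then there is $c>0$ such that, for all large $\zeta\in\R^d$,
\[
\sum_{k\ge0}\big\|\zeta_1\lambda_1^k+\dots+\zeta_d\lambda_d^k\big\|^2\ge c\log|\zeta|.
\]
\end{lemma}

\textit{Proof}. Put $\theta_i=1/\lambda_i$. By taking a countable union, we may fix $d$ and an integer $B\ge2$, and consider only vectors $\theta\in[1+1/B,B]^d$ whose coordinates differ by at least $1/B$. In this proof constants depend only on $d$ and $B$.

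For $z\in\R^d$ with $1\le|z|\le B$, let $u_k=\sum_iz_i\theta_i^k$, and let $a_k$ be an integer nearest to $u_k$. Call $(\theta,z)$ \emph{$(n,\delta)$-bad} if $\sum_{k=0}^n\|u_k\|^2\le\delta n$. We first count the sequences $(a_k)_{0\le k\le n}$ which come from bad pairs.

For two pairs $(\theta,z)$ and $(\theta',z')$, the difference $u-u'$ satisfies a monic linear recurrence of order $2d$ with bounded coefficients. Thus
\[
|u_k-u_k'|\le C_1\max_{k-2d\le l<k}|u_l-u_l'|.
\]
Consequently the previous terms leave $O(1)$ choices for $a_k$. Put $\eta=1/(4C_1+4)$. If $k\ge2d$, the previous terms leave only one choice among the pairs with $\|u_l\|\le\eta$ for $k-2d\le l\le k$. For a bad pair, the set of $k\le n$ with $\|u_k\|>\eta$ has at most $\delta n/\eta^2$ elements. Summing over the possibilities for this set, we find at most $Ce^{\beta(\delta)n}$ sequences, where $\beta(\delta)\to0$ as $\delta\to0$.

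Suppose that $(\theta,z)$ and $(\theta',z')$ give the same sequence, so that $|u_k-u_k'|\le1$ for $0\le k\le n$. Choose $i$ with $|z_i|\ge1$. Apply the operator $\prod_{l\ne i}(\sigma-\theta_l)\prod_l(\sigma-\theta_l')$ to $u-u'$, and evaluate at $k=n-2d+1$. Only the term containing $\theta_i^k$ survives, and we get $\theta_i^n\prod_l|\theta_i-\theta_l'|\le C$. So $\theta_i$ is within $C(1+1/B)^{-n/d}$ of a coordinate of $\theta'$.

Hence there is a union $E(n,\delta)$ of at most $Ce^{\beta(\delta)n}$ intervals of length $C(1+1/B)^{-n/d}$ which contains a coordinate of $\theta$ for every $(n,\delta)$-bad pair. The set $E(\delta)=\limsup_nE(n,\delta)$ has dimension at most $C\beta(\delta)$. Therefore $E'=\limsup_{l\to\infty}E(1/l)$ has dimension zero.

If no coordinate of $\theta$ lies in $E'$, then there is $\delta>0$ such that, for all large $n$, no pair $(\theta,z)$ is $(n,\delta)$-bad. Given a large $\zeta$, choose $n$ so that $z=M^n\zeta$ satisfies $1\le|z|\le B$. Then $n$ is comparable to $\log|\zeta|$, and the sum in the statement is at least $\sum_{k=0}^n\|u_k\|^2>\delta n$. We take for $E_0$ the set of $\lambda\in(0,1)$ with $1/\lambda\in E'$. $\blacksquare$

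\medskip

Let $E_1$ be the set of $\lambda\in(0,1)$ such that $\lambda^k\in E_0$ for some integer $k\ge1$. It has dimension zero, and it does not depend on the digits or on the weights.

\begin{theorem}\label{th:ac}
Suppose that the system is free on the axes and that no $\lambda_i$ lies in $E_1$. If $1<q<\infty$ and $H_q(p)>\chi([d])$, then $\mu$ has a density in $L^q$.
\end{theorem}

The threshold is the correct one: if $H_q(p)<\chi([d])$, then $D_q(\mu)<d$ and there is no such density. Letting $q\downarrow1$, we also see that $\mu$ is absolutely continuous as soon as $H(p)>\chi([d])$.

\medskip

\textit{Proof}. Choose $k\ge2$ with $(k-1)H_q(p)>k\chi([d])$. Write $\mu=\mu'*\mu''$, where $\mu''$ is the law of the sum of the terms of $X_\infty$ whose index is divisible by $k$. The measure $\mu'$ is self-affine, with matrix $M^k$, alphabet $\Lambda^{k-1}$ and product weights. Its system is again free on the axes, so $D_q(\mu')=d$ by Corollary \ref{cor:balls}.

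Let $v$ be the difference of two digits with distinct indices. All its coordinates are non-zero, and for some $c>0$,
\[
|\widehat{\mu''}(\zeta)|\le\exp\Big(-c\sum_{n\ge0}\big\|\zeta\cdot M^{kn}v\big\|^2\Big).
\]
Lemma \ref{lem:EK}, applied to $\lambda_1^k,\dots,\lambda_d^k$, gives $|\widehat{\mu''}(\zeta)|=O(|\zeta|^{-\delta})$ for some $\delta>0$.

Let $\mu=\sum_{j\ge0}\mu*\phi_j$ be a Littlewood--Paley decomposition. For $j\ge1$, let $\tilde\phi_j$ be the usual kernel adapted to a slightly larger annulus, so that $\phi_j=\phi_j*\tilde\phi_j$. Then
\[
\mu*\phi_j=(\mu'*\phi_j)*(\mu''*\tilde\phi_j).
\]
Since $D_q(\mu')=d$ and the kernels decay rapidly,
\[
\|\mu'*\phi_j\|_{L^q}\le C\exp\Big(\frac{jd\log2-H_q(\mu';[0,2^{-j})^d)}{q'}\Big)=2^{o(j)}.
\]
Convolution with $\mu''*\tilde\phi_j$ has norm $O(1)$ on $L^1$ and $L^\infty$, and norm $O(2^{-\delta j})$ on $L^2$. By the Riesz--Thorin theorem, its norm on $L^q$ decays exponentially in $j$. Hence $\sum_j\|\mu*\phi_j\|_{L^q}<\infty$. $\blacksquare$

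\medskip

\textit{Proof of Theorem \ref{th:mainbis}}. Take $E=E_1\cup(\cR\cap(0,1))$. For $\gamma,\lambda\notin E$ the system is free on the axes, and $H_q(p)=\log2$ for every $q$. So the first part follows from Theorem \ref{th:ac}.

For the second part, note that $\gamma^2,\lambda^2\notin E$ as well. Separating even and odd indices expresses $\mu_{\gamma,\lambda}$ as the convolution of $\mu_{\gamma^2,\lambda^2}$ with an invertible linear image of itself. Both factors have $L^2$ densities by the first part, so their convolution is continuous. $\blacksquare$

\section{Extensions and remarks}\label{sec:ext}

\subsection{Ergodic measures}

Feng and Hu \cite{FH} proved that, when $\om$ has an ergodic law, the law of $X_\infty$ is exact dimensional, with dimension
\[
\sum_{k=1}^d\frac{\kappa([k])-\kappa([k-1])}{\chi_k}.
\]
The numbers $\kappa([k])$ are their projection entropies. Proposition \ref{prop:main} expresses each of them in terms of exact coincidences. If the system is free on the axes, then $\kappa([k])=\min\{h,\chi([k])\}$. The dimension is then the minimum of $d$ and the Lyapunov dimension. This extends \cite[Theorem 1.2]{Ra26} from Bernoulli measures to all ergodic measures.

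\subsection{The set of exceptions}\label{sec:exc}

Formula \eqref{eq:balls} also measures the loss at most of the parameters where Theorem \ref{th:main} detects one. It holds for $\mu_{\gamma,\lambda}$, for all $1<q\le\infty$, whenever $\lambda>1/2$ and $(\gamma,\lambda)$ lies outside the countable set $\cR\times\cR$.

Indeed, let $\lambda_1=\lambda$ and $\lambda_2=\gamma$. The hypothesis of Corollary \ref{cor:balls} is automatic if $J_1=\varnothing$ is a minimizer. Otherwise $g_q(\{1\})<\chi_1<\log2$, so $\lambda\in\cR$ and hence $\gamma\notin\cR$. In \eqref{eq:Lq} for $J=[2]$, the set $\{1\}$ then gives a smaller value than $\varnothing$, and $\{1,2\}$ gives a smaller value than $\{2\}$. Thus $J_2\supset\{1\}=J_1$.

In the region $\gamma\lambda>1/2$, Theorem \ref{th:mainbis} places the exceptions inside $(E\times(0,1))\cup((0,1)\times E)$, a set of dimension $1$. On the other hand, it is shown in \cite[Section 4.2]{Sh06} that this region contains segments, with $1/\lambda$ a Pisot number, along which $\dim_HK_{\gamma,\lambda}<2$. So the pairs in this region for which $K_{\gamma,\lambda}$ has zero area form a set of Hausdorff dimension exactly $1$. The same is true of the pairs for which $\mu_{\gamma,\lambda}$ is singular.

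\subsection{Open questions}

Theorem \ref{th:main} covers every parameter in its region, but Theorem \ref{th:mainbis} does not, and the set $E$ is not explicit. We have not been able to decide whether $K_{\gamma,\lambda}$ has positive area for \emph{all} $\gamma,\lambda\notin\cR$ with $\gamma\lambda>1/2$. The corresponding statement for the measure would imply that the classical Bernoulli convolution is absolutely continuous for every transcendental parameter above $1/\sqrt2$. As far as we know this is open; see \cite{CFMZ} for algebraic parameters.

Our argument also does not give non-empty interior when $1/2<\gamma\lambda<1/\sqrt2$. For $\gamma\lambda\ge1/\sqrt2$, Hare and Sidorov \cite{HS} proved it for all parameters.

\end{document}
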